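# A phase transition for genealogies under negative selection: from Kingman's coalescent to the Bolthausen–Sznitman coalescent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wright–Fisher model of Muller's ratchet, in which $N$ individuals acquire deleterious mutations of effect $s$ at rate $\mu$. In the moderate mutation-selection regime $\mu=N^{-\beta}$, $\mu/s=c\log N$, we determine the limiting equilibrium genealogy whenever $\beta+c\neq1$. If $\beta+c<1$, it is Kingman's coalescent with effective population size $N^{1-c}$, as predicted by Charlesworth, Morgan and Charlesworth. If $\beta+c>1$, it is a delayed Bolthausen–Sznitman coalescent on an explicit time scale of order $N^\beta\log N$. For general parameters with $\mu/s\to\infty$, and a population started at mutation-selection balance, we give a necessary and sufficient condition for the Kingman limit with effective size $Ne^{-\mu/s}$.

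## 1 Introduction

Genetic diversity varies far less between species than population size does. Selection against deleterious mutations is a classical candidate for explaining this observation, known as Lewontin's paradox [6]. Charlesworth, Morgan and Charlesworth [7] predicted that a non-recombining population under negative selection has the genealogy of a neutral population whose size is that of its mutation-free class. Boenkost and Tourniaire [4] proved a statement of this kind for a branching Brownian motion built to imitate the Wright–Fisher dynamics.

In this work we treat the Wright–Fisher model itself, with fixed population size and fitness-proportional selection. We prove the prediction of [7] and locate the point where it fails. We also identify the genealogy that replaces it, which has multiple mergers although no mutation is beneficial.

The model is defined in Section 1.1 and the results are stated in Section 1.2. Sections 1.3 and 1.4 discuss their interpretation and earlier work.

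### 1.1 The model

Let $\mu>0$ and $s\in(0,1/2]$ depend on $N$, and set
$$q=1-s=e^{-\sigma},\qquad \theta=\mu/s,\qquad N_e=Ne^{-\theta}.$$
Each generation has $N$ individuals. The type $x_n(i)$ of individual $i$ in generation $n$ is its number of mutations. Independently, each member of generation $n+1$ picks parent $i$ with probability proportional to $q^{x_n(i)}$. Its type is that of its parent plus an independent copy of a Poisson($\mu$) variable $\xi$. This is Haigh's model [11]. In an infinite population the Poisson($\theta$) profile is invariant, so $N_e$ is the predicted size of the best class.

**Equilibrium.** Adding a constant to all types does not affect the dynamics. In each generation all individuals pick the same parent with probability at least $N^{-N}$, and the type differences then have a fixed law. Hence the process of type differences and parent choices has a unique stationary version indexed by $\mathbb Z$, which attracts every initial condition. We call it the *equilibrium*.

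**The moderate mutation-selection regime.** As in [4, 13], this means
$$\mu=N^{-\beta},\qquad \theta=c\log N,\qquad \beta\in(0,1),\ c>0. \tag{1.1}$$
If $\beta+c>1$, then $\ell:=(1-\beta)/c\in(0,1)$, and we define $\Lambda>0$ by
$$G(\Lambda)=\ell,\qquad\text{where } G(\lambda):=1-e^{-\lambda}\big(1+\lambda+\lambda^2/2\big). \tag{1.2}$$

### 1.2 Main results

Sample $k\ge2$ individuals independently and uniformly from one generation. Let $d^N=(d^N_{ij})_{i<j}$ be the numbers of generations back to their pairwise most recent common ancestors. Let $d^{\rm K}$ be the array of coalescence times in Kingman's coalescent, where each pair of blocks merges at rate 1. Let $d^{\rm BS}$ be the same array for the Bolthausen–Sznitman coalescent [5], where any $j$ out of $b$ blocks merge at rate $(j-2)!\,(b-j)!/(b-1)!$. We write $\Rightarrow$ for convergence in law as $N\to\infty$.

**Theorem 1 (Kingman regime).** *Assume (1.1) with $\beta+c<1$. At equilibrium,*
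$$d^N/N^{1-c}\Rightarrow d^{\rm K}.$$

**Theorem 2 (Bolthausen–Sznitman regime).** *Assume (1.1) with $\beta+c>1$, and let $T_N=\Lambda/s=c\Lambda N^\beta\log N$. At equilibrium,*
$$d^N/T_N\Rightarrow (1+d^{\rm BS}_{ij})_{i<j}.$$

The last result gives the exact range of validity of the Kingman limit and does not assume (1.1). For a population started in generation 0 and sampled in generation $\tau$, we put $d^N_{ij}=\tau$ if there is no common ancestor.

**Theorem 3 (Sharp criterion).** *Assume that $\theta\to\infty$ and that the initial types are i.i.d. Poisson($\theta$). The following are equivalent.*

1. *For all $k$ and $T>0$, a sample from generation $\lfloor TN_e\rfloor$ satisfies $d^N/N_e\Rightarrow d^{\rm K}\wedge T$.*
2. *$Nse^{-\theta}/\log\theta\to\infty$.*

Condition 2 fails on the line $\beta+c=1$. We do not identify the genealogy on that line.

### 1.3 Biological motivation

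Neutral diversity is proportional to the pair coalescence time. By Theorems 1 and 2, for $\beta+c\ne1$,
$$\frac{\log d^N_{12}}{\log N}\longrightarrow\max(1-c,\beta)\qquad\text{in probability}.$$
Negative selection therefore does produce a power law, but the exponent cannot fall below $\beta$. Once this value is reached, the shape of the tree changes and no effective population size describes it. Lineages spend $T_N$ generations travelling back to the fittest classes without merging. They then undergo the multiple mergers usually associated with rapid adaptation.

### 1.4 Connection with previous work

The closest rigorous work is [4]. There, particles reproduce independently, selection is replaced by a killing boundary, and the limiting genealogy is binary for every $c\in(0,1)$. Theorem 1 shows that the time scale $N^{1-c}$ found there is the true one when $\beta+c<1$. Theorem 2 shows that it is not when $\beta+c>1$, where the best class is lost repeatedly.

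Both regimes had been predicted. The picture of [7] was refined in [23]. Condition 2 of Theorem 3 appears as a heuristic separation of time scales in [13, Section 3.1], following [10, 11]. Neher and Hallatschek [19] argued that a rapidly clicking ratchet has a delayed Bolthausen–Sznitman genealogy; see also [9, 18]. Khudiakova, Boenkost and Tourniaire [16] studied the transition by simulation, postulating Beta-coalescents. Equation (1.2) is, to leading order, the travelling-wave formula of Rouzine, Wakeley and Coffin [21].

Rigorous work on the classical ratchet includes finiteness of the click time [1] and a small-noise expansion [12]. More is known under tournament selection [13, 14]. Bolthausen–Sznitman limits were proved for branching Brownian motion with absorption [2], and by Schweinsberg [22] for a fixed-size population with rare beneficial mutations. We know of no earlier proof of either limit for the model in regime (1.1).

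Several tools are borrowed. The martingales of Section 2.1 are the unnormalised measures of Feynman–Kac particle systems [8]. The link between stable family sizes and the Bolthausen–Sznitman coalescent comes from [3, 5, 20], and was used heuristically for fitness waves in [19]. Our spine is a nonlinear variant of that of [17]. The sign-change argument in Section 7 is the classical variation-diminishing property [15].

## 2 Outline of the proof

We write $\langle X_n,f\rangle=\sum_if(x_n(i))$. The filtration $(\mathcal F_n)$ records types and parents, and may include auxiliary independent randomness. The letters $K,\delta$ denote positive constants that may change from line to line. "W.h.p." means with probability tending to 1, and $o_P(1)$ denotes a term tending to 0 in probability.

### 2.1 A family of martingales

For $j\in\mathbb N_0\cup\{\infty\}$, define
$$Z_n(j)=\sum_iq^{jx_n(i)},\qquad W_n(j)=\frac{Z_n(j)}{N}e^{\theta(1-q^j)},\qquad P_n=\prod_{i=0}^{n-1}W_i(1),$$
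where $Z_n(\infty)$ is the number of individuals of type 0. Define $m_n$ by $q^{m_n}=Z_n(1)/N$. An individual of type $x$ has on average $q^{x-m_n}$ children, and $W_n(1)=q^{m_n}e^\mu$. Since $\mathbb E[q^{j\xi}]=e^{-\mu(1-q^j)}$,
$$\mathbb E[W_{n+1}(j)\mid\mathcal F_n]=W_n(j+1)/W_n(1). \tag{2.1}$$
Hence, for $\tau\le\infty$,
$$M^\tau_n:=P_nW_n(\tau-n),\qquad n\le\tau,$$
is a martingale, with $M_n^n=P_n$ and $M_n^{n+1}=P_{n+1}$. Restricting the sum in $Z_n(\tau-n)$ to the descendants of a set $A$ gives a martingale $M^{\tau,A}_n$. The fraction of generation $\tau$ descending from $A$ is $M^{\tau,A}_\tau/M^\tau_\tau$.

A sum of independent $[0,1]$-valued variables has variance at most its mean. Thus
$$\operatorname{Var}(M^{\tau,A}_{n+1}\mid\mathcal F_n)\le e^{-\theta q^{\tau-n-1}}\,M^{\tau,A}_nM_n^{n+1}/N_e. \tag{2.2}$$
By Cauchy–Schwarz and induction,
$$\sup_\tau\mathbb E[(M_n^\tau)^2]\le e^{n/N_e}\sup_j\mathbb E[W_0(j)^2]. \tag{2.3}$$

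**Lemma 2.1.** *Let $\Phi_n\ge0$ and $g_n>0$ be adapted, with*
$$\operatorname{Var}(\Phi_{n+1}\mid\mathcal F_n)\le\mathbb E[\Phi_{n+1}\mid\mathcal F_n]=g_n\Phi_n.$$
*Put $\Pi_n=g_0\cdots g_{n-1}$ and, for $S>0$, $\nu=\sup\{n:\sum_{j=1}^n1/\Pi_j\le S\}$. Then*
$$\mathbb E\Big[\sup_{n\le\nu}(\Phi_n/\Pi_n-\Phi_0)^2\,\Big|\,\mathcal F_0\Big]\le4S\Phi_0 .$$

*Proof.* The process $R_n=\Phi_n/\Pi_n$ is a martingale with conditional variances at most $R_n/\Pi_{n+1}$, and $\nu$ is a stopping time, which we may assume bounded. Given $\mathcal F_0$,
$$\mathbb E\sum_{n<\nu}R_n/\Pi_{n+1}=\mathbb E\Big[R_\nu\sum_{n<\nu}1/\Pi_{n+1}\Big]\le S\Phi_0.$$
Apply Doob's inequality. ∎

### 2.2 The Bolthausen–Sznitman coalescent

For $\alpha\in(0,1)$, a ${\rm PD}_\alpha$ partition is obtained by sampling independently from the normalised jumps of an $\alpha$-stable subordinator on $[0,1]$. Two given indices share a block with probability $1-\alpha$. The Bolthausen–Sznitman coalescent is the Markov process whose transition over time $t$ merges the current blocks according to an independent ${\rm PD}_{e^{-t}}$ partition [5], [20, Theorem 14].

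### 2.3 Heuristics

In the Kingman regime, lineages need about $s^{-1}\log\theta$ generations to reach the best class. By (2.2), the noise accumulated during that time is negligible under the criterion of Theorem 3. This is proved in Section 3.

For Theorem 2, we first show that the type profile is, on a logarithmic scale, a wave of speed $\mu e^{-\Lambda}$ (Section 4). The mean fitness can then be predicted over a time of order $1/s$, during which Laplace transforms of family sizes solve a discrete FKPP equation. We need its solutions to be homogeneous of some degree $\alpha$ in their terminal condition.

This degree is the survival probability of a killed spine. Differentiating the equation in time gives an energy identity, which determines that probability from the macroscopic path of the spine alone (Section 6). No fine description of the front is needed. Finally, we show that the law of the ancestors does not depend on the sampling time (Section 7). This allows us to iterate over successive time intervals (Section 5).

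## 3 The Kingman regime

In this section $Y_n=Z_n(\infty)$ and $M_n=M_n^\infty$, so that $Y_n/N_e=M_n/P_n$.

**Proposition 3.1.** *Assume $\theta\to\infty$, $sN_e/\log\theta\to\infty$ and $\sup_j\mathbb E[(W_0(j)-1)^2]\to0$. Then a sample from generation $\tau=\lfloor TN_e\rfloor$ satisfies $d^N/N_e\Rightarrow d^{\rm K}\wedge T$.*

*Proof.* Choose integers $D$ with $s^{-1}\log\theta\ll D\ll N_e$, so that $\theta q^D\to0$.

*Step 1: $P_n$ is close to $M_n$.* By (2.2) and (2.3), up to generation $\tau$ the increments of our martingales over at most $D$ generations are uniformly $o(1)$ in $L^2$. Moreover,
$$M_n^{n+D}-e^{-\theta q^D}M_n\ \text{ is nonnegative and has mean }o(1). \tag{3.1}$$
Hence $\sup_{n\le\tau}\mathbb E|P_n-M_n|\to0$. For $n<D$, both terms are close to 1.

*Step 2: $M_n$ stays away from 0.* Let $\nu$ be the first $n$ with $M_n\le\varepsilon$. For $n<\nu\wedge\tau$, put $\eta_n=M_{n+1}/M_n-1$ and $w_n=P_{n+1}/(N_eM_n)$. Given $\mathcal F_n$, the variable $Y_{n+1}$ is binomial with mean $1/w_n$. So $\eta_n$ is centred with variance at most $w_n$, and
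$$\mathbb P(\eta_n<-1/2\mid\mathcal F_n)\le e^{-1/(8w_n)}\le Kw_n^2.$$
Step 1 and (2.3) give $\sum w_n\le T+o_P(1)$ and $\mathbb E\sum w_n^2\to0$. Since $\log(1+\eta)\ge\eta-\eta^2$ for $\eta\ge-1/2$, Markov's inequality yields $\limsup_N\mathbb P(\nu\le\tau)\le K/\log(1/\varepsilon)$, with $K$ independent of $\varepsilon$. With Step 1, this gives
$$\sum_{n\le\tau}\Big|\frac1{Y_n}-\frac1{N_e}\Big|=\frac1{N_e}\sum_{n\le\tau}\frac{|P_n-M_n|}{M_n}=o_P(1). \tag{3.2}$$

*Step 3: the genealogy.* Let $A$ be a set in generation $\tau-D$. By (2.2), (3.1) and Step 2, the fraction of generation $\tau$ descending from $A$ equals, up to $o_P(1)$, the fraction of class 0 that lies in $A$. Taking for $A$ the whole of class 0 shows that w.h.p. all ancestors of the sample have type 0.

Next, include each individual in $A$ independently with probability $1/2$. The fraction then tends to $1/2$. Two sampled individuals both descend from $A$ with probability $\frac14+\frac14\mathbb P(\text{same ancestor})$, so the ancestors are w.h.p. distinct.

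Given all the types, individuals of type 0 choose their parents independently and uniformly in class 0. A given pair of such lineages merges in generation $n$ with probability $1/Y_n$, and mergers involving more lineages have probability $O(Y_n^{-2})$. The result follows from (3.2). ∎

*Proof of Theorem 3.* For Poisson initial types, $W_0(j)$ has mean 1 and variance at most $1/N_e$. So condition 2 implies condition 1.

Conversely, suppose that $sN_e\le K\log\theta$ along a subsequence. Take $T=1/(4K)$ and $\tau=\lfloor TN_e\rfloor$, so that $\theta q^\tau\ge\sqrt\theta$. We may assume $\tau\ge1$, since otherwise $d^N=0$. Let $A$ be a random half of generation 0, as in Step 3. By (2.2) and (2.3), $M_\tau^{\tau,A}$ and $M_\tau^\tau$ have variances $O(e^{-\sqrt\theta})$, and their means are $1/2$ and 1. Hence $d_{12}^N=\tau$ w.h.p., and condition 1 fails. ∎

**Lemma 3.2.** *Assume (1.1) with $\beta+c<1$. At equilibrium, with types counted from the best class of generation 0, $\sup_j|W_0(j)-1|=o_P(1)$.*

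*Proof.* Now let $D=\lceil3\log N/s\rceil$, so that $6D/N_e\le N^{-\delta}$. Whenever $Y_n\ge1$,
$$W_n(j)/W_n(\infty)=1+O(1/N)\qquad\text{for all } j\ge D. \tag{3.3}$$
Count types from the best class of generation $n-D$, and let $\mathcal G_n(K)$ be the event $\sum_{i=n-D}^{n-1}1/Y_i\le KD/N_e$. Call a probability *negligible* if it is smaller than every power of $1/N$.

*Step 1: the probability of $\mathcal G_n(6)\cap\{\sup_j|W_n(j)-1|>\varepsilon\}$ is negligible.* Write $W_{i+1}(j)=(1+\eta_i(j))W_i(j+1)/W_i(1)$. Then
$$\log\frac{W_n(j)}{W_n(\infty)}=\log\frac{W_{n-D}(j+D)}{W_{n-D}(\infty)}+\sum_{i=n-D}^{n-1}\log\frac{1+\eta_i(j+n-i-1)}{1+\eta_i(\infty)} .$$
Each $1+\eta_i$ is a sum of conditionally independent $[0,1]$-valued variables divided by its mean, and this mean is at least $Y_i/2$. Thus $\mathbb E[e^{z\eta_i}\mid\mathcal F_i]\le e^{2z^2/Y_i}$ for $|z|\le Y_i/2$.

Stop before $\sum1/Y_i$ exceeds $N^{-\delta}$, and use $z=\pm N^{\delta/2}$ and $z=\pm\sqrt{Y_i}$. Outside a negligible event we get $|\sum_i\eta_i|\le N^{-\delta/4}$ and $\eta_i^2\le N^{\delta/2}/Y_i$, simultaneously for all the sums above with $j\le D$. With (3.3), $W_n(j)/W_n(\infty)\to1$ uniformly in $j$. The claim follows since $W_n(0)=1$.

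Applying Step 1 successively to $n=0,\dots,2D-1$ gives $Y_n\ge N_e/2$ for these $n$ on $\mathcal G_0(4)$. So $\mathbb P(\mathcal G_0(4)\setminus\mathcal G_{2D}(4))$ is negligible.

*Step 2: entrance.* Start from any configuration whose best type is 0, and let $\hat{\mathbb P}$ have density $M_{2D}/M_0$. For $D\le n<2D$, (3.3) gives
$$\hat{\mathbb E}[N_e/Y_n]\le\mathbb E[P_n]/M_0=W_0(n)/W_0(\infty)\le2 .$$
Thus $\hat{\mathbb P}(\mathcal G_{2D}(4))\ge1/2$. We have $M_0\ge e^\theta/N$, and $\mathbb E[M_{2D}^2]\le2e^{2\theta}$ by (2.3). By Cauchy–Schwarz, $\mathbb P(\mathcal G_{2D}(4)\mid\mathcal F_0)\ge1/(8N^2)$.

At equilibrium, stationarity now gives
$$\frac{\mathbb P(\mathcal G_0(4)^c)}{8N^2}\le\mathbb P(\mathcal G_{2D}(4)\setminus\mathcal G_0(4))=\mathbb P(\mathcal G_0(4)\setminus\mathcal G_{2D}(4)).$$
So $\mathcal G_0(4)$ holds w.h.p., and Step 1 concludes the proof. ∎

*Proof of Theorem 1.* By Lemma 3.2, Proposition 3.1 applies after conditioning on an $\mathcal F_0$-event whose probability tends to 1. Let $T\to\infty$. ∎

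## 4 The fitness wave

From now on we assume (1.1) with $\beta+c>1$ and work at equilibrium. We write $[t]=\lfloor t/\sigma\rfloor$ and note that $\sigma\theta=\mu(1+O(s))$. Let $b_n$ and $\bar x_n$ be the smallest and the mean type, so that $b_n\le m_n\le\bar x_n$. We normalise $b_0=0$ and define
$$r_n=\frac{m_n-b_n}\theta,\qquad C_n(\lambda)=\frac1\theta\log\Big(s\sum_ie^{-\lambda(x_n(i)-b_n)}\Big),\quad\lambda\ge0 .$$
The function $C_n$ is convex and nonincreasing, and $C_n(0)\to\ell$. The next lemma is proved in the Appendix.

**Lemma 4.1.** *Let $T>0$.*

1. *$\mathbb E[b_1-b_0]\le\mu$ and $\mathbb E[\bar x_0-m_0]\le\mu$.*
2. *$\sup_{|n|\le[T]}r_n$ is tight.*
3. *W.h.p., $m_{n'}\le m_n+\mu(n'-n)+1$ for all $-[T]\le n\le n'\le[T]$.*
4. *$\mu\,\#\{i:x_0(i)\le\sqrt\theta\}\to\infty$ in probability.*

In particular, $C_0$ has Lipschitz constant $r_0+o_P(1)$, which is tight, so rounding of times is harmless below. Put $\rho(\lambda)=1-(1+\lambda)e^{-\lambda}$.

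### 4.1 Growth near the front

**Lemma 4.2.** *Fix $h,\varepsilon>0$ and $\lambda\ge0$. W.h.p., if $m_n\ge\theta(\rho(\lambda)+2h)$ for $0\le n\le[h]$, then generation $[h]$ contains at least*
$$s^{-1}\exp\Big(\sigma\sum_{0\le n<[h]}m_n-\theta\big(h\rho(\lambda)+h^2+\varepsilon\big)\Big)$$
*individuals of type at most $\theta he^{-\lambda}+2\sqrt\theta$.*

*Proof.* Let $w=e^{-\lambda}$ and $\varepsilon'\in(0,h/2)$. Note that $\rho(\lambda)=1-w+w\log w$. By Stirling's formula, for a large constant $B$ and $n_B=\lceil B/\mu\rceil$,
$$p:=\mathbb P({\rm Poi}(\mu n_B)\le w\mu n_B)\ge e^{-(\rho(\lambda)+\varepsilon')\mu n_B}.$$
Let $n^+$ be the smallest multiple of $n_B$ that is at least $n$, and put
$$\psi_n(x)=\mathbb P\big(x+{\rm Poi}(\mu(n^+-n))\le\sqrt\theta+w\mu n^+\big),\qquad\Phi_n=\langle X_n,\psi_n\rangle.$$
Then $\mathbb E\psi_{n+1}(x+\xi)=\psi_n(x)$, unless $n_B$ divides $n$, in which case $\mathbb E\psi_{n+1}(x+\xi)\ge p\,\psi_n(x)$. For $n\le[h]$, $\psi_n$ vanishes above $\theta hw+2\sqrt\theta$. On the event in the statement, Lemma 2.1 therefore applies with
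$$\Pi_n\ge p\exp\Big(\sigma\sum_{i<n}m_i-\mu n(\rho(\lambda)+h+2\varepsilon')\Big)\ge p\,e^{(h-2\varepsilon')\mu n}$$
and $S=K/\mu$. By Lemma 4.1(4), w.h.p. $\Phi_{[h]}\ge\Pi_{[h]}/\mu$. Take $\varepsilon'$ small. ∎

We deduce that, for fixed $T,h>0$, w.h.p.
$$\sup_{|n|\le[T]}r_n\le5\qquad\text{and}\qquad b_{[h]}\le4h\theta. \tag{4.1}$$
Indeed, if $r_{[1]}>4$, then Lemma 4.1(3) gives $m_n\ge2\theta$ for $0\le n\le[1]$. Lemma 4.2 with $h=1$ and $\lambda=0$ then produces $s^{-1}e^{(1-\varepsilon)\theta}>N$ individuals, which is absurd. Stationarity and Lemma 4.1(3) give the first bound. For the second, if $m_n\ge2h\theta$ for all $n\le[h]$, use Lemma 4.2 with $\lambda=0$. Otherwise use $b_{[h]}\le m_{[h]}$ and Lemma 4.1(3).

### 4.2 The loss of the martingales

Define the *loss* $\mathcal L^\tau_{n,n'}=-\theta^{-1}\log(M^\tau_{n'}/M^\tau_n)$. It is additive in time and invariant under shifts of the types. By Markov's inequality it is at least $-o_P(1)$. If $\sigma n\to h$ and $\sigma(\tau-n)\to\lambda$, the definition of $M^\tau$ reads
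$$C_n(\lambda)=C_0(\lambda+h)+\lambda\frac{b_n}\theta+\frac\sigma\theta\sum_{0\le i<n}m_i-h+e^{-\lambda}(1-e^{-h})-\mathcal L^\tau_{0,n}+o_P(1). \tag{4.2}$$
Apply Lemma 2.1 to the part of $Z_i(\tau-i)$ that comes from a set $A$ in generation 0. Here $g_i\ge e^{-\mu}$, so
$$\mathbb E\big[(M_n^{\tau,A}-M_0^{\tau,A})^2\mid\mathcal F_0\big]\le4\sigma n\,e^{\theta(\sigma n-C_0(\sigma\tau))}(M_0^\tau)^2. \tag{4.3}$$
Thus there is no loss where $C$ is positive. The next lemma gives a second criterion.

**Lemma 4.3.** *Suppose $r_0\ge\rho(L)-o_P(1)$ for some $L\in[0,\infty]$. If $\lambda+h<L$, the loss in (4.2) is $o_P(1)$.*

*Proof.* By stationarity and Lemma 4.1(3), the lower bound on $r_n$ holds uniformly on bounded intervals of rescaled time.

Suppose first that $\rho(\lambda)+3h<\rho(L)$. Lemma 4.2 and the identity $\rho(\lambda)+\lambda e^{-\lambda}=1-e^{-\lambda}$ give
$$C_n(\lambda)-\lambda\frac{b_n}\theta\ge\frac\sigma\theta\sum_{i<n}m_i-h(1-e^{-\lambda})-h^2-o_P(1).$$
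Comparing with (4.2), we obtain
$$\mathcal L^\tau_{0,n}\le C_0(\sigma\tau)+h^2+o_P(1).$$
Now cut $[0,h]$ into steps of length $h'$. By (4.3) there is no loss before the first grid generation $i$ with $C_i(\sigma(\tau-i))\le2h'$. From that generation on, the last display bounds the loss by $2h'+h^2+o_P(1)$. As $h'$ is arbitrary, $\mathcal L^\tau_{0,n}\le h^2+o_P(1)$.

For general $h$, apply this bound to $J$ equal subintervals and let $J\to\infty$. ∎

### 4.3 Convergence of the profile

For $L\in[0,\infty]$, let
$$C^L(\lambda)=\int_\lambda^\infty(y-\lambda)(e^{-y}-e^{-L})_+\,dy.$$
Then $C^L(0)=G(L)$ and $-(C^L)'(0)=\rho(L)$. Put $v=e^{-\Lambda}$ and $\rho_*=\rho(\Lambda)$. We shall often use
$$1-v-\rho_*=v\Lambda,\qquad-(C^\Lambda)'(\lambda)=e^{-\lambda}-v(1+\Lambda-\lambda)\quad(\lambda\le\Lambda). \tag{4.4}$$

**Proposition 4.4.** *In probability, $C_0\to C^\Lambda$ locally uniformly, $r_0\to\rho_*$, and $b_{[t]}/\theta\to vt$. Moreover, if $\sigma\tau\to\lambda<\Lambda$, the fraction of generation $\tau$ descending from an $\mathcal F_0$-measurable set $A$ is $M_0^{\tau,A}/M_0^\tau+o_P(1)$.*

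*Proof.* Take a subsequence along which $(r_0,C_0)\Rightarrow(r,C)$. The function $C$ is convex and nonincreasing, with $C(0)=\ell$ and $-C'(0+)\le r$. Also $C\ge0$, by Lemma 4.1(4). Define the constant $L\in[0,\infty]$ by
$$\rho(L)=1\wedge\operatorname{ess\,inf}r.$$

By Lemma 4.3, (4.2) and stationarity, $C(\lambda)-e^{-\lambda}(1-e^{-h})$ is convex on $(0,L-h)$ for each rational $h>0$. Hence $C''\ge(e^{-\lambda}-e^{-L})_+$ as measures. So $R=C-C^L$ is convex and bounded, with $R(\infty)\ge0$. It is therefore nonincreasing and nonnegative. In particular $\delta:=R(0)=\ell-G(L)\ge0$, and $L<\infty$.

Suppose that $\delta>0$. On the event $\{C(L+1)\le\delta/2\}$, convexity gives $-R'(0+)\ge\delta/(2L+2)$.

To treat the complement, note that (4.1) and (4.2) give, for $\lambda\le L+1$,
$$C_0(\lambda+h)\ge C_{[h]}(L+1)-4h(L+1)-h(5+4h)-o_P(1).$$
Fix $h$ so small that the right side exceeds $2h$ w.h.p. when $C_{[h]}(L+1)\ge\delta/2$. On that event there is no loss, by (4.3). So on $\{C(L+1)>\delta/2\}$ we have $C''\ge e^{-\lambda}(1-e^{-h})$ on $(L,L+1)$, whence $-R'(0+)\ge e^{-L-1}(1-e^{-h})$.

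In both cases $r\ge\rho(L)-R'(0+)$ exceeds $\rho(L)$ by a deterministic positive amount. This contradicts the definition of $L$. Hence $\delta=0$, $L=\Lambda$ and $C=C^\Lambda$.

Insert this limit in (4.2) for two values $\lambda<\Lambda-h$. We find
$$b_{[h]}/\theta\to vh,\qquad\frac\sigma\theta\sum_{i<[h]}m_i\to\rho_*h+vh^2/2.$$
The first limit extends to all times by stationarity. The second, with Lemma 4.1(3), gives $r\le\rho_*+2h$, so $r=\rho_*$. The last assertion follows by applying (4.3) on finitely many short intervals, since $C^\Lambda(\lambda)>0$. ∎

## 5 Convergence of genealogies

We now prove Theorem 2 from the following proposition, whose proof occupies Sections 6 and 7.

**Proposition 5.1.** *There exist $h_0>0$ and a stationary sequence of $\mathcal F_n$-measurable probability measures $\pi_n$ on generation $n$, with $\max_i\pi_n(i)=o_P(1)$, such that the following holds.*

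*Let $\sigma(\tau-n)\to\Lambda+h$ with $h\in(0,h_0)$, and put $\alpha=e^{-h/\Lambda}$. Let $A_1,\dots,A_p$ be an $\mathcal F_n$-measurable partition of generation $n$ with $(\pi_n(A_l))_l\Rightarrow(y_l)_l$. Then the fractions of generation $\tau$ descending from the $A_l$ converge in law to $(\Sigma_l/\sum_j\Sigma_j)_l$. Here, given $y$, the $\Sigma_l$ are independent with Laplace transforms $e^{-y_lz^\alpha}$.*

*Proof of Theorem 2.* For two random $k$-tuples in generation $n$, write $\mathbf I\approx\mathbf J$ if the joint laws of their ancestral partitions differ by $o(1)$ at any fixed number of generations $\le n$. These generations may depend on $N$.

Let $\mathbf I_n^\tau$ be the ancestors in generation $n$ of a sample from generation $\tau$. Define $\mathbf J_n^h$ by drawing a ${\rm PD}_{e^{-h/\Lambda}}$ partition and assigning to its blocks independent individuals with law $\pi_n$. Let $\mathbf J^0_n$ be an i.i.d. sample from $\pi_n$; its entries are w.h.p. distinct. We claim that
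$$\mathbf I_n^\tau\approx\mathbf J_n^h\qquad\text{if }\sigma(\tau-n)\to\Lambda+h,\quad h\in(0,h_0). \tag{5.1}$$

By inclusion–exclusion, it suffices to compare probabilities of finite intersections of events "entries $i$ and $j$ have the same ancestor in generation $n'$". For each such event, give independent uniform signs to generation $n'$, inherited by descendants. The indicator of the event is the conditional mean of the product of the signs of the two entries.

These signs split generation $n$ into finitely many colours $A_l$, so we need only compare the laws of the colours of the two tuples. Colouring the jumps of a stable subordinator independently with probabilities $y_l$ gives total masses $(\Sigma_l)$. Hence (5.1) follows from Proposition 5.1, applied along subsequences.

Now let $\sigma(n'-n)\to h<h_0$, and take $\tau=n'+[\Lambda+\eta]$ with $\eta$ small. Apply (5.1) at $n'$ and at $n$. The ancestors of $\mathbf J_{n'}^\eta$ in generation $n$ are then $\approx\mathbf J_n^{h+\eta}$. Letting $\eta\to0$, we obtain
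$$\big(\text{ancestors of }\mathbf J^0_{n'}\text{ in generation }n\big)\approx\mathbf J_n^h. \tag{5.2}$$

This holds for every $k$. Use (5.1) once and then (5.2) repeatedly. The ancestral partitions at $[\Lambda+h_1],\dots,[\Lambda+h_p]$ generations before the sample then converge jointly, for any $0<h_1<\dots<h_p$ with $h_1$ and all gaps below $h_0$. By Section 2.2, the limit is the Bolthausen–Sznitman coalescent at times $h_1/\Lambda,\dots,h_p/\Lambda$. Adding intermediate times removes the restriction on the gaps. Since $\sigma\sim s$, the theorem follows. ∎

## 6 Spine estimates

Fix $t_1\in(0,\Lambda)$ with $C^\Lambda(t_1)>t_1$. Put $t_0=t_1/2$, $n_0=[t_0]$ and $n_1=[t_1]$.

We condition on $\mathcal F_0$. Passing to subsequences, we may treat $X_0$ as deterministic, with $r_0\to\rho_*$ and $C_0\to C^\Lambda$. The conclusions of Proposition 4.4 for generations $n_0$ and $n_1$ remain valid in probability.

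### 6.1 The backward equation

The predicted value of $m_n$ is
$$\hat m_n=\frac1\sigma\log\frac{Z_0(n)}{Z_0(n+1)}+\frac\mu\sigma(1-q^n),$$
so that $q^{\hat m_n}e^\mu=W_0(n+1)/W_0(n)$. Both terms are monotone in $n$. By convexity and (4.4),
$$\sup_{n\le n_1}\big|\hat m_n/\theta-\rho_*-v\sigma n\big|\to0,\qquad\sum_{n<n_1}|\hat m_{n+1}-\hat m_n|\le K\theta. \tag{6.1}$$
Let $\varphi(z)=1-e^{-z}$ and $\chi(z)=z/(e^z-1)$. Consider nonnegative solutions of
$$u_n(x)=q^{x-\hat m_n}\,\mathbb E\,\varphi(u_{n+1}(x+\xi)),\qquad x\in\mathbb N_0. \tag{6.2}$$
This is the log-Laplace equation of the branching process in which type $x$ has Poisson($q^{x-\hat m_n}$) children. Solutions are increasing and concave in their terminal condition. Since $1/\varphi(z)\ge1/z+1/2$ and $q^{-\hat m_n}\le e^{K\mu}$, a solution with terminal generation $n'\le n_1$ satisfies
$$\sup_xu_n(x)\le K\big(\mu+1/(n'-n)\big). \tag{6.3}$$

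**Lemma 6.1.** *There is $\delta>0$ with the following property. Let $0\le n\le n'\le n_1$. Let $(A_l)$ be a partition of generation $n$ and let $(u^l)$ be solutions of (6.2) up to $n'$, all $\mathcal F_n$-measurable. Let $\Phi_j$ be the sum over $l$ of $u_j^l$ evaluated on the descendants of $A_l$ in generation $j$. Then, for large $N$,*
$$\mathbb E\,\big|\mathbb E[e^{-\Phi_{n'}}\mid\mathcal F_n]-e^{-\Phi_n}\big|\le e^{-\delta\theta}.$$

*Proof.* The process $\kappa_j=P_j/W_0(j)=M_j^j/M_0^j$ is predictable. By (4.3) and the choice of $t_1$, $\mathbb E(\kappa_j-1)^2\le e^{-\delta_0\theta}$ for $j\le n_1$ and some $\delta_0>0$. Also,
$$\log(\kappa_{j+1}/\kappa_j)=\sigma(\hat m_j-m_j)\le K\mu.$$
Put $\varepsilon=e^{-\delta_0\theta/4}$. A union bound on a grid of spacing $\lceil\varepsilon/\mu\rceil$ shows that $\sup_{j\le n_1}|\log\kappa_j|\le K\varepsilon$ with probability at least $1-K\theta\varepsilon$. We stop the process just before this bound fails.

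We have $\mathbb E[e^{-\kappa_{j+1}\Phi_{j+1}}\mid\mathcal F_j]=(1-y/N)^N$. Summing over generation $j$ and omitting the index $l$,
$$y=\sum q^{x-m_j}\mathbb E\varphi(\kappa_{j+1}u_{j+1}(x+\xi)),\qquad\text{whereas}\qquad\kappa_j\Phi_j=\sum q^{x-m_j}\kappa_{j+1}\mathbb E\varphi(u_{j+1}(x+\xi)).$$
For $\kappa\in[1/2,2]$ we have
$$\Big|\log\frac{\varphi(\kappa z)}{\kappa\varphi(z)}\Big|\le|\log\kappa|\,(1\wedge z).$$
Moreover $|e^{-y}-e^{-y'}|\le|\log(y/y')|$ and $|(1-y/N)^N-e^{-y}|\le1/N$. So the one-step drift of $e^{-\kappa_j\Phi_j}$ is at most $1/N+K\varepsilon(1\wedge\sup u_{j+1})$ in absolute value. By (6.3), these errors add up to at most $n_1/N+K\theta\varepsilon$. Finally, $n_1/N=e^{-(\ell+o(1))\theta}$. ∎

### 6.2 The spine and its trajectory

Let $\lambda=\lambda_N$ converge to a limit in $(\Lambda-t_0,\Lambda)$, and put
$$f(x)=s\exp\big(-\lambda(x-\theta vt_1)-\theta C^\Lambda(\lambda)\big).$$
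By Proposition 4.4, there is $\varepsilon_N\to0$ with $\varepsilon_N\theta\to\infty$ and $\log\langle X_{n_1},f\rangle=o_P(\varepsilon_N\theta)$. Call $a>0$ *admissible* if $|\log a|\le\varepsilon_N\theta$. Let $u=u^a$ solve (6.2) with $u_{n_1}=af$. It is positive and nonincreasing in $x$. Throughout this section $a$ is admissible.

The *spine* $(\zeta_j)$ is the Markov chain that moves from $x$ in generation $j$ to $x+i$ with probability
$$\mathbb P(\xi=i)\,q^{x-\hat m_j}\varphi(u_{j+1}(x+i))/u_j(x).$$
Its steps are stochastically dominated by $\xi$. On arrival in generation $j$ it is declared *killed* with probability $1-\chi(u_j(\zeta_j))$; the path itself continues. Differentiating (6.2) shows that a variation $\dot u$ of the solution satisfies
$$\frac{\dot u_n(x)}{u_n(x)}=\mathbb E_{n,x}\Big[\frac{\dot u_j(\zeta_j)}{u_j(\zeta_j)};\ \text{alive at }j\Big]. \tag{6.4}$$
In particular, the probability of survival from $(n,x)$ to $n_1$ is $S_n(x)=a\,\partial_a\log u_n^a(x)$.

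Define
$$t_\lambda=t_1+\lambda-\Lambda,\qquad\lambda(t)=\Lambda-(t-t_\lambda)_+,\qquad\gamma(t)=\int_0^te^{-\lambda(y)}dy,\qquad\alpha_t=e^{-(t_\lambda-t)_+/\Lambda}.$$
We use the same letters for their limits, and note that $t_0<t_\lambda<t_1$. Since $\varphi(z)\le z$, $u$ is below the solution of the linearised equation. By (6.1) and (4.4), this gives, for $t=\sigma j\ge t_\lambda$,
$$u_j(x)\le s\exp\big(-\lambda(t)(x-\theta vt)-\theta C^\Lambda(\lambda(t))+o(\theta)\big). \tag{6.5}$$

**Lemma 6.2.** *Let $t\in\{0,t_0\}$, and let $X$ be a configuration of $N$ nonnegative types such that*
$$\theta^{-1}\log\big(s\langle X,e^{-z(x-\theta vt)}\rangle\big)\to C^\Lambda(z)\qquad\text{for all }z\ge0.$$
*Let $\mathbb S$ be the path measure of the spine started in generation $[t]$ from the finite measure $u_{[t]}(x)X(dx)$. For each $\eta>0$ there is $\delta>0$ such that, for large $N$ and all admissible $a$,*
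$$\mathbb S\Big(\sup_j|\zeta_j/\theta-\gamma(\sigma j)|>\eta\Big)\le e^{-\delta\theta},\qquad\mathbb S[e^{\Lambda\zeta_{n_1}}]\le e^{K\theta}.$$

*Proof.* The second bound follows from the linear estimate $u_{[t]}(x)\le se^{K\theta-\Lambda x}$ and the domination of the steps by $\xi$.

For the first we take $t=0$; the other case differs by a translation. The weight of a path $(x_0,\dots,x_j)$ is at most
$$X(\{x_0\})\,u_j(x_j)\prod_{i<j}q^{x_i-\hat m_i}\,\mathbb P(\xi=x_{i+1}-x_i).$$
Let $\mathbb T$ be the law of the walk with initial law proportional to $e^{-\Lambda x}X(dx)$ and independent Poisson steps of means $\mu e^{-\lambda(\sigma(i+1))}$. Put $\Delta_i=x_i/\theta-v\sigma i$. Summation by parts, (6.1) and (4.4) bound the density of $\mathbb S$ with respect to $\mathbb T$, up to generation $j$, by
$$\frac{u_j(x_j)}s\exp\Big\{\theta\Big(\lambda(\sigma j)\Delta_j+C^\Lambda(\lambda(\sigma j))-\sigma\sum_{i<j\wedge[t_\lambda]}\Delta_i+o(1)\Big)\Big\},$$
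uniformly over paths.

Fix $\varepsilon>0$, and stop at the first $j\le[t_\lambda]$ with $\Delta_j\le-\varepsilon e^{\sigma j/\Lambda}$. By (6.3), $u_j/s\le K\theta$, so the density at this time is at most $e^{-\theta(\Lambda\varepsilon-o(1))}$. This bounds the total mass of the stopped paths. On the other paths, the density at $j=n_1$ is at most $e^{\theta(3\Lambda\varepsilon+o(1))}$.

Under $\mathbb T$, a deviation of size $\eta$ has probability at most $e^{-\delta(\eta)\theta}$, by Chernoff's bound. For the initial position this uses $C^\Lambda(\Lambda)=(C^\Lambda)'(\Lambda)=0$. Choose $\varepsilon<\delta(\eta)/(6\Lambda)$. ∎

### 6.3 The energy identity

Call a sequence of probability laws of the spine *localised* if
$$\sup_j|\zeta_j/\theta-\gamma(\sigma j)|=o_P(1)\qquad\text{and}\qquad\mathbb Ee^{\Lambda\zeta_{n_1}}\le e^{K\theta}.$$
By Jensen's inequality, every exponential moment of $\zeta_{n_1}/\theta$ is then bounded. Conditioning on an event whose probability is bounded below preserves localisation.

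Let $p_j(x)\le\mu$ be the probability that the spine moves from $(j,x)$, and define the *energy*
$$\mathcal E_j(x)=\frac1\mu\Big(\frac{u_{j+1}(x)}{u_j(x)}-1\Big).$$
Consider $j\le n_1-2/\mu$, so that $u\le K\mu$ by (6.3). We have $1-p_j=e^{-\mu}q^{x-\hat m_j}\varphi(u_{j+1})/u_j$. Hence $|\mathcal E_j(x)|\le Ke^{x/\theta}$, and
$$\mathcal E_j(x)=1-\frac{p_j(x)}\mu-\frac{\hat m_j-x}\theta+\frac1\mu\log\frac{u_{j+1}(x)}{\varphi(u_{j+1}(x))}+O(\mu e^{3x/\theta}). \tag{6.6}$$
The logarithm lies in $[0,u_{j+1}(x)]$. By considering the event that the spine does not move, we also get
$$\mathbb E\big[(u_j\vee u_{j+1})(\zeta_j);\text{ alive at }j\big]\le4\,\mathbb P(\text{first killed at }j+1). \tag{6.7}$$

**Lemma 6.3.** *Consider a localised spine started in generation $n$, with $\sigma n\to t<t_\lambda$. For $t'\in(t,t_1]$,*
$$\mathbb P(\text{alive at }[t'])=\frac{\mathbb E[\mathcal E_n(\zeta_n)]}{v\Lambda}\,\frac{\alpha_t}{\alpha_{t'}}+o(1).$$
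*Moreover, $\mathcal E_n(\zeta_n)\le v\Lambda+o_P(1)$ and $S_n(\zeta_n)\le\alpha_t+o_P(1)$.*

*Proof.* Put $V_j=\mathbb P(\text{alive at }j)$ and $H_j=\mathbb E[\mathcal E_j(\zeta_j);\text{ alive at }j]$. Along a subsequence, $H_n$ converges and $V_{[y]}\to V(y)$ for a monotone function $V$. We compute the limit of $H$ in two ways.

First, dividing (6.2) at $j+1$ by (6.2) at $j$ gives
$$(1+\mu\mathcal E_j(x))\,e^{-\sigma(\hat m_{j+1}-\hat m_j)}=\mathbb E_{j,x}\Big[\frac{\varphi(u_{j+2})}{\varphi(u_{j+1})}(\zeta_{j+1})\Big].$$
The ratio on the right is $1+\mu\chi(u_{j+1})\mathcal E_{j+1}+O(\mu^3\mathcal E_{j+1}^2)$. Therefore
$$H_{j+1}-H_j=-(V_j+O(\mu))\frac{\hat m_{j+1}-\hat m_j}\theta+O(\mu^2).$$
There are $O(\theta/\mu)$ steps, and $\mu\theta\to0$. Summing by parts and using (6.1), we see that $H_{[y]}$ converges to a function satisfying
$$H(y)=H(t)-v\int_t^yV,\qquad t\le y<t_1,$$
where $H(t)=\lim H_n$.

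Second, we integrate (6.6) over an interval $I$ of rescaled time. By (6.7), the logarithmic term contributes $O(\sigma/\mu)=o(1)$. The mean step of the spine is $p_j+O(\mu^2)$. So $\frac\sigma\mu\sum_j\mathbb E[p_j(\zeta_j);\text{ alive at }j]$ is, up to $o(1)$, the mean displacement of $\zeta/\theta$ during $I$ before killing. By localisation, this tends to $\int_IV\gamma'$. Hence, almost everywhere,
$$H(y)=V(y)\big(1-\gamma'(y)-\rho_*-vy+\gamma(y)\big)=v\,\lambda(y)V(y).$$
The last equality follows from (4.4) for $y\le t_\lambda$, and from $\gamma''=\gamma'$ for $y>t_\lambda$.

Comparing the two expressions, $V$ is continuous on $(t,t_1)$, with
$$V(t+)=H(t)/(v\Lambda),\qquad(\lambda V)'=-V.$$
Thus $V'=-V/\Lambda$ before $t_\lambda$, and $V'=0$ afterwards. By (6.5) and $\gamma(y)\ge vy$, w.h.p. there is no killing near $t_1$. This proves the formula.

Letting $t'\downarrow t$ shows that every localised spine has $\limsup\mathbb E[\mathcal E_n(\zeta_n)]\le v\Lambda$, and hence $\limsup\mathbb E[S_n(\zeta_n)]\le\alpha_t$. If one of the last two assertions failed, conditioning on its failure would contradict these bounds. ∎

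The prefactor in Lemma 6.3 accounts for killing immediately after the start. The next lemma shows that this does not occur at time $t_0$. From now on, $\alpha=\alpha_{t_0}$.

**Lemma 6.4.** *Let $\mathbb S$ start in generation 0 from $u_0X_0$. Uniformly in admissible $a$,*
$$\mathbb S\big[|S_{n_0}(\zeta_{n_0})-\alpha|;\text{ alive at }n_0\big]\le o(1)\,\mathbb S(\text{alive at }n_1)+\theta^{-2}.$$

*Proof.* It suffices to consider admissible sequences with $\mathbb S(\text{alive at }n_0)\ge\theta^{-2}$. For $j\le n_0$, let $\mathbb E_j$ denote expectation under $\mathbb S$ conditioned on being alive at $j$. These laws are localised, uniformly in $j$, by Lemma 6.2.

The survival weight $\chi(u_{j+1}(x))$ is nondecreasing in $x$. So
$$\mathbb E_{j+1}[\zeta_{j+1}]\ge\mathbb E_j[\zeta_{j+1}]\ge\mathbb E_j[\zeta_j]+\mathbb E_j[p_j(\zeta_j)].$$
The average of $\mathbb E_j[p_j]/\mu$ over $j\le n_0/2$ is therefore at most $v+o(1)$. By (6.6) and (4.4), some $j\le n_0/2$ satisfies $\mathbb E_j[\mathcal E_j(\zeta_j)]\ge v\Lambda-o(1)$.

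Apply Lemma 6.3 from this generation. Survival to $n_0$ has probability bounded below, and the conditional probability of surviving from $n_0$ to $n_1$ tends to $\alpha$. That is, $\mathbb E_{n_0}[S_{n_0}]\to\alpha$. Lemma 6.3 also gives $S_{n_0}\le\alpha+o_P(1)$ under this law. Hence $\mathbb E_{n_0}|S_{n_0}-\alpha|\to0$, which proves the lemma. ∎

## 7 Stable family sizes (Proof of Proposition 5.1)

### 7.1 Homogeneity

Write $\Phi_n(a)=\langle X_n,u_n^a\rangle$. This is increasing and concave in $a$.

**Lemma 7.1.** *W.h.p. there is $a^*$ with $\Phi_{n_0}(a^*)=1$ and $|\log a^*|\le\varepsilon_N\theta/2$. For every $z>0$,*
$$\big\langle X_{n_0},|u_{n_0}^{za^*}-z^\alpha u_{n_0}^{a^*}|\big\rangle=o_P(1).$$

*Proof.* Lemma 6.1 gives $\mathbb Ee^{-\Phi_{n_0}(a)}=\mathbb Ee^{-a\langle X_{n_1},f\rangle}+o(1)$. Taking $a=e^{\pm\varepsilon_N\theta/2}$ proves the first claim.

Let $g=|S_{n_0}-\alpha|\le1$. Apply Lemma 6.1 between generations 0 and $n_0$, with terminal condition $(1+zg)u_{n_0}^a$ and $z\ge0$. The two expressions being compared are Laplace functionals, of the population and of the branching process respectively. Their second derivatives in $z$ are therefore bounded by $\sup_yy^2e^{-y}\le1$. So their first derivatives at $z=0$ differ by $O(e^{-\delta\theta/2})$. By (6.4), this reads
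$$\mathbb E\big[\langle X_{n_0},gu_{n_0}^a\rangle e^{-\Phi_{n_0}(a)}\big]=e^{-\Phi_0(a)}\,\mathbb S[g(\zeta_{n_0});\text{ alive at }n_0]+O(e^{-\delta\theta/2}).$$
Now $\mathbb S(\text{alive at }n_1)=a\Phi_0'(a)$ and $\int\Phi_0'e^{-\Phi_0}da\le1$. Integrating over admissible $a$ and using Lemma 6.4, we get
$$\mathbb E\int\big\langle X_{n_0},|a\,\partial_au_{n_0}^a-\alpha u_{n_0}^a|\big\rangle\,e^{-\Phi_{n_0}(a)}\,\frac{da}a\longrightarrow0 .$$
For $a$ between $a^*$ and $za^*$, concavity gives $\Phi_{n_0}(a)\le1\vee z$. Integrating $\partial_a(a^{-\alpha}u^a_{n_0})$ over this range gives the second claim. ∎

### 7.2 Independence of the sampling time

Define a probability measure on generation $n_0$ by
$$\pi^\lambda(i)=u_{n_0}^{a^*}(x_{n_0}(i)),$$
and take the uniform measure if $a^*$ does not exist.

**Lemma 7.2.** *For any two sequences $\lambda,\lambda'$ as in Section 6.2, $\sum_i|\pi^\lambda(i)-\pi^{\lambda'}(i)|=o_P(1)$.*

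*Proof.* We condition on $\mathcal F_{n_0}$ and pass to a subsequence. We may then assume that $\lambda\ge\lambda'$, and that the conclusions of Lemma 7.1 (for rational $z$) and of Proposition 4.4 at generation $n_0$ hold deterministically.

Let $u,u'$ be the two solutions, each with its own $a^*$. Let $\zeta,\zeta'$ be their spines, started in generation $n_0$ from the probability measures $u_{n_0}X_{n_0}$ and $u'_{n_0}X_{n_0}$. Both are localised, by Lemma 6.2. Suppose for a contradiction that
$$\langle X_{n_0},(u_{n_0}-u'_{n_0})_+\rangle=\langle X_{n_0},(u'_{n_0}-u_{n_0})_+\rangle\ge\delta>0.$$

For any other solution $\tilde u$, (6.2) gives
$$\Big(1-\frac{\tilde u_j}{u_j}\Big)(x)=\mathbb E_{j,x}\Big[\frac{\chi(u_{j+1})}{\chi(u_{j+1}-\tilde u_{j+1})}\Big(1-\frac{\tilde u_{j+1}}{u_{j+1}}\Big)(\zeta_{j+1})\Big]. \tag{7.1}$$
The derivative of $\log\chi$ lies in $(-1,0)$ on $\mathbb R$, and is at most $-1/2$ on $\mathbb R_+$. So the first factor in the expectation lies in $[e^{-\tilde u_{j+1}},1]$, and is at most $e^{-\tilde u_{j+1}/2}$ when $\tilde u\le u$.

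*Step 1: the variable $U=\sum_{n_0<j\le n_1}u_j(\zeta_j)$ and its inverse are tight.* Iterate (7.1) with $\tilde u=u^{za^*}$, and use Lemma 7.1. By concavity, $\tilde u$ lies between $u$ and $zu$. We obtain
$$\mathbb Ee^{-zU/2}\ge\frac{1-z^\alpha}{1-z}-o(1)\quad(z<1),\qquad\mathbb Ee^{-zU}\le\frac{z^\alpha-1}{z-1}+o(1)\quad(z>1).$$
Let $z\to0$ and $z\to\infty$. The same argument applies to $U'=\sum_ju'_j(\zeta'_j)$.

*Step 2: separation of the spines.* The function $u_j-u'_j$ changes sign at most once, from $+$ to $-$. This is clear for $j=n_1$. For the backward induction, suppose that $g=\varphi(u_{j+1})-\varphi(u'_{j+1})$ is nonnegative up to $x_0$ and nonpositive beyond. Then $\mathbb Eg(x+\xi)\le0$ for $x>x_0$. For $x\le x_0$, the ratio $\mathbb Eg(x+\xi)/\mathbb P(\xi=x_0-x)$ is nonincreasing in $x$, because the Poisson weights are log-concave. This proves the claim.

Use (7.1) with $\tilde u=u'$, stopped when $u\le u'$ at the position of the spine. It shows that, with probability at least $\delta$, $u_j(\zeta_j)>u'_j(\zeta_j)$ for all $j$. Symmetrically, with probability at least $\delta$, $u'_j(\zeta'_j)>u_j(\zeta'_j)$ for all $j$.

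In particular there is a largest type $z_j$ with $u_j(z_j)>u'_j(z_j)$. Put $Q_j=u_j(z_j)$, which is deterministic. On the two events above we have $\zeta_j\le z_j$ and $\zeta'_j>z_j$, respectively. By monotonicity,
$$\mathbb P\big(u_j(\zeta_j)\ge Q_j\text{ for all }j\big)\ge\delta,\qquad\mathbb P\Big(U'\le\sum_jQ_j\Big)\ge\delta. \tag{7.2}$$
Given its path, $\zeta$ survives with probability at least $e^{-U}$. By Step 1, the events
$$F_j=\{\text{alive at }j,\ u_j(\zeta_j)\ge Q_j\}$$
all have probability at least some $\delta'>0$.

*Step 3: $\sum_jQ_j\to0$.* The spine $\zeta$ survives to $n_1$ with probability $a^*\Phi_{n_0}'(a^*)$. This tends to $\alpha$, by Lemma 7.1 and concavity. Lemma 6.3 then gives
$$\mathbb P(\text{alive at }[t])\to\alpha/\alpha_t\qquad\text{uniformly on }[t_0,t_1]. \tag{7.3}$$
Fix a small $\varepsilon>0$. Apply Lemma 6.3 to the spine conditioned on being alive at $j$. By (7.3), its energy has mean $v\Lambda+o(1)$, and it is at most $v\Lambda+o_P(1)$. Hence $\mathcal E_j(\zeta_j)\to v\Lambda$ in $L^1$ under this law, uniformly for $\sigma j\le t_\lambda-\varepsilon/2$.

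Fix $B$, let $n_B=\lceil B/\mu\rceil$, and condition on $F_j$, where $\sigma j\le t_\lambda-\varepsilon$. During the next $n_B$ generations the spine is w.h.p. not killed. With sums over these generations, the previous paragraph and (6.7) give
$$\sum_i\big(\mu|\mathcal E_i(\zeta_i)-v\Lambda|+u_{i+1}(\zeta_i)\big)=o_P(1).$$
By (6.6), $\sum_i|p_i(\zeta_i)-v\mu|=o_P(1)$. So the number of jumps is asymptotically Poisson($vB$). W.h.p. all jumps have size 1 and occur where $p_i/\mu=v+o(1)$. Since $p_i(x)/\mu=u_{i+1}(x+1)/u_{i+1}(x)+O(\mu)$, each jump multiplies $u$ by $v+o(1)$. Therefore
$$\frac{u_{j+n_B}(\zeta_{j+n_B})}{u_j(\zeta_j)}\Rightarrow e^{v\Lambda B}\,v^{{\rm Poi}(vB)} .$$
The limit has mean $e^{\omega B}$, where $\omega=v(\Lambda-1+e^{-\Lambda})>0$. By Fatou's lemma, for large $N$ and all such $j$,
$$\mathbb E\big[u_{j+n_B}(\zeta_{j+n_B});\text{ alive at }j+n_B\big]\ge\tfrac12\delta'e^{\omega B}Q_j .$$
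By (6.7), the left sides add up to at most 4. As $B$ is arbitrary, $\sum_{\sigma j\le t_\lambda-\varepsilon}Q_j\to0$.

The generations with $|\sigma j-t_\lambda|\le\varepsilon$ contribute at most $K\varepsilon/\delta'+o(1)$, by (6.7) and (7.3). The later ones contribute $o(1)$, by (6.5), localisation and (7.2). Letting $\varepsilon\to0$ completes Step 3.

The second bound in (7.2) now contradicts the tightness of $1/U'$. ∎

### 7.3 Conclusion

*Proof of Proposition 5.1.* Take $h_0=t_0$ and $\pi_{n_0}=\pi^{\Lambda-t_0/2}$, and define $\pi_n$ for other $n$ by shifting time. By (6.3), $\max_i\pi_n(i)\le K\mu$ w.h.p.

By stationarity we may take $n=n_0$. Put $\lambda=\sigma(\tau-n_1)$. Then $\lambda\to\Lambda-t_0+h$, so $t_\lambda\to t_0+h$ and $\alpha_{t_0}\to e^{-h/\Lambda}$.

Let $\Sigma_l^N$ be the sum of $a^*f$ over the descendants of $A_l$ in generation $n_1$. Lemmas 6.1, 7.1 and 7.2 give, for $z_1,\dots,z_p>0$,
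$$\mathbb E\Big[\exp\Big(-\sum_lz_l\Sigma_l^N\Big)\,\Big|\,\mathcal F_{n_0}\Big]=\exp\Big(-\sum_lz_l^\alpha\,\pi_{n_0}(A_l)\Big)+o_P(1).$$
Hence $(\Sigma^N_l)_l\Rightarrow(\Sigma_l)_l$. Since $f(x)$ is proportional to $q^{(\tau-n_1)x}$ and $\lim\lambda<\Lambda$, the last part of Proposition 4.4 applies from generation $n_1$. It shows that the fractions in generation $\tau$ are $\Sigma_l^N/\sum_j\Sigma_j^N+o_P(1)$. ∎

## Appendix: A priori estimates

*Proof of Lemma 4.1.* Let $\tilde x_n$ and $\tilde V_n$ be the mean and variance of the types under the weights $q^{x_n(i)}$. Convexity of $j\mapsto\log Z_n(j)$ gives $\tilde x_n\le m_n\le\bar x_n$. Also $\mathbb E[\bar x_{n+1}\mid\mathcal F_n]=\tilde x_n+\mu$.

**(1)** For fixed $N$, the time to the common ancestor of a generation has geometric tails, so $\bar x_0-b_0$ is integrable. Stationarity gives
$$0\le\mathbb E[b_1-b_0]=\mathbb E[\bar x_1-\bar x_0]=\mu-\mathbb E[\bar x_0-\tilde x_0].$$
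This proves (1), and also $\mathbb E[\bar x_0-\tilde x_0]\le\mu$.

**(2)** Let $\nu$ be the first $n\ge0$ with $r_n\le2$. We show that $\mathbb E\nu\le K/\sigma$. Let $Y_n\ge1$ be the size of the current best class. Before $\nu$, its number of unmutated children is binomial with mean at least $e^\mu Y_n$. So, up to $\nu$, $Y$ dominates the chain
$$Y'_0=1,\qquad Y'_{n+1}=1\vee{\rm Bin}(N,Y'_n/N).$$
If $\mathsf B\sim{\rm Bin}(N,y/N)$ with $1\le y\le N/2$, then
$$\mathbb E[\mathsf B\log\mathsf B]-y\log y\ge\mathbb E(\sqrt{\mathsf B}-\sqrt y)^2\ge\delta.$$
The last step uses the Paley–Zygmund inequality: the variance of $\mathsf B$ is at least $y/2$, and its fourth central moment is at most $4y^2$.

Let $y_0=\lceil32/\mu\rceil$. When $Y'$ first enters $[y_0,\infty)$, its mean is at most $2y_0$. By optional stopping for $Y'\log Y'$, this takes a mean time at most $Ky_0\log N$.

From a size at least $y_0$, apply Lemma 2.1 with $S=1/\mu$. With probability at least $1/2$, the class has size at least $e^{\mu n}y_0/2$ after $n$ further generations, up to time $\nu$. As its size is at most $N$, time $\nu$ then occurs within $\log N/\mu$ generations. Repeating these attempts gives $\mathbb E\nu\le K\log N/\mu\le K'/\sigma$.

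Finally, let $n_2=[R+2T+1]$. On $\{\nu\le[R]\}$, the process $m_n-b_\nu+\mu(n_2-n)$, $\nu\le n\le n_2$, is a nonnegative supermartingale. It starts below $(R+2T+3)\theta$ and dominates $\theta r_n$. The maximal inequality, with $R$ large, and stationarity give (2).

**(3)** Let $x,x'$ be independent uniform picks from generation $n$, with types counted from $b_n$. Then
$$\bar x_n-\tilde x_n=\frac{\mathbb E[(x-x')(q^{x'}-q^x)]}{2\,\mathbb E[q^x]},\qquad|q^{x'}-q^x|\ge\sigma|x-x'|\,q^{x+x'}.$$
Hence $\tilde V_n\le q^{b_n-m_n}(\bar x_n-\tilde x_n)/\sigma$. By (2), w.h.p. $q^{b_n-m_n}\le2$ throughout the interval, and we stop if this fails.

The martingale differences $\bar x_{n+1}-\tilde x_n-\mu$ have conditional variances $(\mu+\tilde V_n)/N$. By the proof of (1), their total variance is $O(\theta/(Ns))\to0$. So w.h.p. their sums over all subintervals are at most 1. Thus, for $n<n'$,
$$m_{n'}\le\bar x_{n'}\le\tilde x_n+\mu(n'-n)+1\le m_n+\mu(n'-n)+1.$$

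**(4)** Now let $Y_n$ count the individuals of type at most $\sqrt\theta$, and let $n_2=\lceil1/\mu\rceil$. Fix $R$. On $\{r_0\le R-1\}$, (3) shows that w.h.p. $Y$ is dominated up to $n_2$ by the chain $Y''$ with $Y''_0=Y_0$ and transitions ${\rm Bin}(N,1\wedge e^{R\mu}Y_n''/N)$.

Put $a_{n_2}=\infty$ and $a_n=e^{R\mu}\varphi(a_{n+1})$. Since $1/\varphi(z)\ge1/z+1/2$, we have $a_0\le2e^{2R}\mu$. Since $(1-y/N)^N\ge e^{-y}-1/N$, the chain $Y''$ is extinct at $n_2$ with probability at least $e^{-a_0Y_0}-n_2/N$. Extinction of $Y$ means that $b_{n_2}>\sqrt\theta$. So for each $A>0$, by (1),
$$e^{-2Ae^{2R}}\,\mathbb P(\mu Y_0\le A,\ r_0\le R-1)\le\mathbb P(b_{n_2}>\sqrt\theta)+o(1)\le2/\sqrt\theta+o(1).$$
Together with (2), this proves (4). ∎

## References

[1] J. Audiffren and E. Pardoux. Muller's ratchet clicks in finite time. *Stochastic Process. Appl.* 123, 2013.

[2] J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. *Ann. Probab.* 41, 2013.

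[3] J. Bertoin and J.-F. Le Gall. The Bolthausen–Sznitman coalescent and the genealogy of continuous-state branching processes. *Probab. Theory Relat. Fields* 117, 2000.

[4] F. Boenkost and J. Tourniaire. Power-law scaling of the effective population size in a branching particle system for moderate mutation-selection. arXiv:2404.17527.

[5] E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. *Commun. Math. Phys.* 197, 1998.

[6] V. Buffalo. Quantifying the relationship between genetic diversity and population size suggests natural selection cannot explain Lewontin's paradox. *eLife* 10, 2021.

[7] B. Charlesworth, M. T. Morgan and D. Charlesworth. The effect of deleterious mutations on neutral molecular variation. *Genetics* 134, 1993.

[8] P. Del Moral. *Feynman–Kac Formulae*. Springer, 2004.

[9] M. M. Desai, A. M. Walczak and D. S. Fisher. Genetic diversity and the structure of genealogies in rapidly adapting populations. *Genetics* 193, 2013.

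[10] A. M. Etheridge, P. Pfaffelhuber and A. Wakolbinger. How often does the ratchet click? Facts, heuristics, asymptotics. In *Trends in Stochastic Analysis*, Cambridge Univ. Press, 2009.

[11] J. Haigh. The accumulation of deleterious genes in a population – Muller's ratchet. *Theor. Popul. Biol.* 14, 1978.

[12] C. S. Heinzel, P. Pfaffelhuber and A. Wakolbinger. A small noise approximation for Muller's ratchet. arXiv:2606.15842.

[13] J. L. Igelbrink, A. González Casanova, C. Smadi and A. Wakolbinger. Muller's ratchet in a near-critical regime: tournament versus fitness proportional selection. *Theor. Popul. Biol.* 158, 2024.

[14] J. L. Igelbrink, C. Smadi and A. Wakolbinger. The tournament ratchet's clicktime process, and metastability in a Moran model. arXiv:2512.24779.

[15] S. Karlin. *Total Positivity*. Stanford Univ. Press, 1968.

[16] K. A. Khudiakova, F. Boenkost and J. Tourniaire. Genealogies under purifying selection. bioRxiv 2024.10.15.618444.

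[17] R. Lyons, R. Pemantle and Y. Peres. Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes. *Ann. Probab.* 23, 1995.

[18] M. J. Melissa, B. H. Good, D. S. Fisher and M. M. Desai. Population genetics of polymorphism and divergence in rapidly evolving populations. *Genetics* 221, 2022.

[19] R. A. Neher and O. Hallatschek. Genealogies of rapidly adapting populations. *Proc. Natl. Acad. Sci. USA* 110, 2013.

[20] J. Pitman. Coalescents with multiple collisions. *Ann. Probab.* 27, 1999.

[21] I. M. Rouzine, J. Wakeley and J. M. Coffin. The solitary wave of asexual evolution. *Proc. Natl. Acad. Sci. USA* 100, 2003.

[22] J. Schweinsberg. Rigorous results for a population model with selection II: genealogy of the population. *Electron. J. Probab.* 22, 2017.

[23] A. M. Walczak, L. E. Nicolaisen, J. B. Plotkin and M. M. Desai. The structure of genealogies in the presence of purifying selection: a fitness-class coalescent. *Genetics* 190, 2012.
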